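\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pat}{\partial_t}
\newcommand{\pax}{\partial_x}
\newcommand{\ep}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{coro}[theorem]{Corollary}

\title{Non--uniqueness of limits of classical solutions to polyconvex elastodynamics with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} We show that no admissibility criterion makes three-dimensional polyconvex elastodynamics well posed in general, even for small smooth data. For an isotropic material arbitrarily close to a neo-Hookean one, we construct a $C^\infty$ initial datum with two different energy conserving solutions. Each of them is a limit of global classical solutions whose data converge in $C^\infty$. Hence the classical solution map has no extension that is continuous from $C^\infty$ to distributions. Both solutions are also vanishing viscosity limits, and each is reached with positive probability under vanishing random perturbations of the datum. The proof uses two shear waves which focus at the same instant without forming shocks, and a stored energy which detects which of them focuses first.

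\section{Introduction}

The motion $y(t,x)$ of a homogeneous hyperelastic body filling $\R^3$ is described by the deformation gradient $F=\nabla y$ and the velocity $v=\pat y$. The pair $U=(F,v)$ solves
\begin{align}
\pat F-\nabla v&=0, \label{eq:E1}\\
\pat v-\Div DW(F)&=0, \label{eq:E2}\\
U(0,\cdot)&=U^0, \label{eq:E3}
\end{align}
where $W$ is the stored energy. The standard constitutive assumption is that $W$ is \emph{polyconvex}, i.e.\ a convex function of $(F,\cof F,\det F)$. Classical solutions break down in finite time, and one passes to weak solutions. These are called \emph{admissible} if
\begin{equation}\label{eq:energy}
\pat\Big(\frac{|v|^2}{2}+W(F)\Big)-\Div\big(DW(F)^Tv\big)\le 0
\end{equation}
in the sense of distributions. For uniformly polyconvex $W$, an admissible solution with values in a compact subset of $\{\det F>0\}$ agrees with the classical solution as long as the latter exists, see \cite[Chapter 5]{Da} and \cite{DST}. It is a long-standing problem whether \eqref{eq:energy} can be strengthened so as to give a well-posed evolution beyond that time. We refer to \cite{Da} for general systems of conservation laws and to \cite[Problem 12]{Ball} for global existence and uniqueness in elasticity. The model result is that of Bianchini and Bressan \cite{BB}: for strictly hyperbolic systems in one dimension and data of small total variation, vanishing viscosity selects a unique solution, which depends continuously on the datum.

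It is known that the energy inequality alone is too weak. In elasticity this was shown by means of cavitating solutions \cite{PS}. For the compressible Euler equations, convex integration gives infinitely many admissible solutions for bounded data \cite{DLS}, for Lipschitz data \cite{CDK} and for $C^\infty$ data \cite{CKMS}. Convex integration has since reached elastodynamics \cite{MQ} and the one-dimensional $p$-system with its energy \cite{Kr}, \cite{LP}. These results leave open that a better criterion discards the additional solutions. The same is true of the non-unique Riemann solutions for quasi-transverse elastic waves \cite{KSC}. For certain model systems, stronger pathologies are known for discontinuous data: loss of continuous dependence \cite{Br}, and sensitivity of the inviscid limit to the way it is taken \cite{Fr}, \cite{Os}.

We prove that in general there is no better criterion. The obstruction involves only classical solutions, so it does not depend on any notion of admissibility. Its closest relative that we know of is Merle's loss of phase after blow-up for the critical Schr\"odinger equation \cite{Me}.

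We start from a compressible neo-Hookean energy
\[
W_0(F)=\tfrac12|F|^2+H(\det F),\qquad H\in C^\infty(0,\infty),\quad H''>0,\quad H'(1)=-1,
\]
and perturb it by a function of the invariants $I(F)=(|F|^2,|\cof F|^2,(\det F)^2)$. Such a perturbation preserves frame indifference and isotropy. We call a field \emph{plane} if it is independent of $x_1$ and $x_2$. Its total variation is taken with respect to $x_3$.

\begin{theorem}\label{t:main}
Let $m\ge2$ and $\theta_0>0$. There is $\omega\in C_c^\infty(\R^3)$ with $\|\omega\circ I\|_{C^m}\le\theta_0$ such that $W=W_0+\omega\circ I$ is the sum of a uniformly convex function of $F$ and of $H(\det F)$, and has the following property. For all $T>0$ and $\theta>0$ there are a plane $C^\infty$ datum $U^0$, two plane weak solutions $U^+$, $U^-$ of \eqref{eq:E1}--\eqref{eq:E3} on $[0,\infty)\times\R^3$, and two families $U^\pm_\delta$, $0<\delta\le\delta_0$, of global plane $C^\infty$ solutions of \eqref{eq:E1}--\eqref{eq:E2}, such that:
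\begin{itemize}
\item[(i)] $U^\pm_\delta(0,\cdot)-U^0$ is supported in a fixed slab and tends to zero uniformly, with all derivatives, as $\delta\to0$;
\item[(ii)] $U^\pm_\delta\to U^\pm$ in $C_{\rm loc}([0,\infty);L^1_{\rm loc})$, and $U^\pm$ satisfy \eqref{eq:energy} with equality;
\item[(iii)] $U^+$ and $U^-$ are smooth and equal for $t<T$, while $U^+(t,\cdot)\ne U^-(t,\cdot)$ for every $t>T$;
\item[(iv)] at all times, all these solutions are uniformly within $\theta$ of $(\id,0)$ and have total variation at most $\theta$.
\end{itemize}
\end{theorem}

\begin{coro}\label{c:main}
Let $W$, $T$, $U^0$ be as above and let $T'>T$. Suppose that a map assigns to every smooth plane datum a distribution on $(0,T')\times\R^3$, and that it returns the classical solution whenever a global one exists. Then this map is not continuous at $U^0$ from $C^\infty$ to $\mathcal D'$.
\end{coro}

Indeed, by (i) and (ii) its value at $U^0$ would have to be both $U^+$ and $U^-$. By weak--strong uniqueness, the corollary covers every criterion that refines \eqref{eq:energy}. Part (iv) shows in addition that the continuous dependence proved in \cite{BB} is lost when strict hyperbolicity is replaced by the existence of a uniformly convex entropy, as for plane elastic waves.

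Viscosity does not remove the ambiguity. Replace \eqref{eq:E2} by the frame-indifferent Kelvin--Voigt law
\begin{equation}\label{eq:KV}
\pat v-\Div DW(F)=\nu\Div\Big[\big(\nabla vF^{-1}+(\nabla vF^{-1})^T\big)\cof F\Big].
\end{equation}
We regard $h\in C_c^\infty(\R;\R^4)$ as a plane perturbation of the components $(F_{13},F_{23},v_1,v_2)$.

\begin{theorem}\label{t:visc}
The objects in Theorem \ref{t:main} can be chosen so that the following holds. For every $T'>T$ there are nonempty sets $\mathcal O^+,\mathcal O^-\subset C^\infty_c(\R;\R^4)$, open for the $C^1$ norm, with this property. If $h\in\mathcal O^\pm$, $0<\delta<\delta(h)$ and $0<\nu<\nu(\delta,h)$, then \eqref{eq:E1}, \eqref{eq:KV} has a smooth plane solution $U^{\nu}_{\delta,h}$ on $[0,T']$ with datum $U^0+\delta h$, and
\[
\lim_{\delta\to0}\,\lim_{\nu\to0}U^{\nu}_{\delta,h}=U^\pm\qquad\text{in }L^1_{\rm loc}([0,T']\times\R^3).
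\]
\end{theorem}

Suppose that $h$ is random and that its law has full support among the smooth functions supported in a sufficiently large interval, as for a nondegenerate Gaussian field. Then each of $U^+$ and $U^-$ is the limit with positive probability. This survival of randomness is known as spontaneous stochasticity. See \cite{Ru} for an account of the rigorous results, and for numerical evidence of it after blow-up from smooth data in a dispersive model.

Let us state the limits of these results. The energy $W$ is constructed for the purpose. Such energies are $C^2$-dense among isotropic ones (Remark \ref{r:dense}), but we make no claim about a prescribed material or about gas dynamics. We do not identify the full limiting law for random $h$, and we do not decide whether the viscous solutions converge when the datum is exactly $U^0$.

Section \ref{s:fw} deals with a single polarization. We construct smooth waves that focus into a jump and remain limits of global classical solutions afterwards. The idea of creating a finite jump from $C^\infty$ data, by a compression wave with infinitely flat ends, is due to Chiodaroli, Kreml, M\'acha and Schwarzacher \cite{CKMS}. We implement it in the classical characteristic coordinates, see \cite{CF}. In Section \ref{s:bp} we couple two polarizations and reduce both theorems to finding one function of two variables, which we call a branching potential. Section \ref{s:se} constructs this function and turns it into an isotropic stored energy.

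\begin{remark}
In Sections \ref{s:fw} and \ref{s:bp} the variable $x$ is one-dimensional, the initial time is $t=-1$ and the singular time is $t=0$. Distances between strains in $\R^2$ are measured in the maximum norm.
\end{remark}

\section{Focusing waves}\label{s:fw}

\begin{definition}
A \emph{ramp} is a nondecreasing function $g\in C^\infty(\R)$ which vanishes on $(-\infty,\frac18]$, equals $1$ on $[\frac78,\infty)$, and takes the value $\frac12$ at exactly one point.
\end{definition}

Let $k(s)=e^{1/s}$ for $s<0$ and $k(s)=0$ for $s\ge0$. We fix a ramp $g$ and numbers $0<\eta\le\frac1{32}$, $0<\ep\le\frac\eta4$, and consider
\begin{equation}\label{eq:p}
\pat q=\pax u,\qquad \pat u=c(q)^2\pax q,\qquad c=\sqrt{1-\ep(k+g)}.
\end{equation}
All derivatives of $c$ are bounded, $\frac12\le 1-\ep\le c\le1=c(0)$, and
\begin{equation}\label{eq:sign}
c'>0\ \text{ on }(-\infty,0),\qquad c'\le0\ \text{ on }[0,\infty).
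\end{equation}
Put $\Phi(q)=\int_0^qc$. Then $|q-\Phi(q)|\le\ep|q|\le\eta$ whenever $|\Phi(q)|\le2$. A smooth pair $(q,u)$ solves \eqref{eq:p} if and only if the Riemann invariants $u\mp\Phi(q)$ are constant along the curves ${\rm d}x/{\rm d}t=\pm c(q)$.

\subsection{Characteristic coordinates}

Let $a,b,X\in C^\infty(\R)$ and $t_0\in\R$. For $(\alpha,\beta)\in\R^2$ define
\[
u=\frac{a(\alpha)+b(\beta)}2,\qquad \varphi=\frac{b(\beta)-a(\alpha)}2,\qquad q=\Phi^{-1}(\varphi),\qquad L=\frac{c'(q)}{4c(q)^2}.
\]
With $c=c(q)$, we look for $Z=(t,x)(\alpha,\beta)$ solving the linear problem
\begin{equation}\label{eq:Z}
x_\beta=c\,t_\beta,\qquad x_\alpha=-c\,t_\alpha,\qquad Z(\sigma,\sigma)=(t_0,X(\sigma)).
\end{equation}
Set $P=\sqrt c\,t_\beta$ and $M=-\sqrt c\,t_\alpha$, so that
\begin{equation}\label{eq:forms}
{\rm d}t=c^{-1/2}(P\dd\beta-M\dd\alpha),\qquad {\rm d}x=c^{1/2}(P\dd\beta+M\dd\alpha).
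\end{equation}
Both forms are closed if and only if $P_\alpha=b'(\beta)LM$ and $M_\beta=-a'(\alpha)LP$. On the diagonal, \eqref{eq:Z} requires $P=M=D$, where $D(\sigma)=X'(\sigma)/(2\sqrt{c(q(\sigma,\sigma))})$. Thus \eqref{eq:Z} is equivalent to the Volterra system
\begin{equation}\label{eq:Vol}
\begin{split}
P(\alpha,\beta)&=D(\beta)-b'(\beta)\int_\alpha^\beta (LM)(\alpha',\beta)\dd\alpha',\\
M(\alpha,\beta)&=D(\alpha)-a'(\alpha)\int_\alpha^\beta (LP)(\alpha,\beta')\dd\beta'.
\end{split}
\end{equation}
Picard iteration gives a unique smooth solution on $\R^2$. Suppose that $P,M\ge0$. Integrating \eqref{eq:forms} from the diagonal along coordinate lines, we find
\begin{equation}\label{eq:cone}
(t-t_0)(\beta-\alpha)\ge0,\qquad |x-X(\alpha)|\le|t-t_0|,\qquad |x-X(\beta)|\le|t-t_0|.
\end{equation}

\begin{lemma}\label{l:char}
Let $X$ be an increasing diffeomorphism of $\R$. If $P,M>0$ on $\R^2$, then $Z$ is a diffeomorphism of $\R^2$, and $(q,u)\circ Z^{-1}$ is a smooth solution of \eqref{eq:p} with Riemann invariants $a(\sigma)$, $b(\sigma)$ at $(t_0,X(\sigma))$. If $X(\sigma)=\sigma$ and $P,M>0$ on the strip $0\le\beta-\alpha\le\Lambda$, one obtains such a solution on $[t_0,t_0+\frac\Lambda2)\times\R$.
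\end{lemma}

\begin{proof}
The Jacobian of $Z$ is $-2PM\neq0$. Along a segment on which $\alpha$ and $\beta$ move in the same direction, $x$ is strictly monotone. Along any other segment, $t$ is. So $Z$ is an injective local diffeomorphism. In the first case it is proper by \eqref{eq:cone}, hence onto. In the second case \eqref{eq:cone} also gives $\beta-\alpha\le2(t-t_0)$. The image of the open strip therefore meets $(t_0,t_0+\frac\Lambda2)\times\R$ in a nonempty set that is open and relatively closed, and so contains it. In both cases $u\mp\varphi$ are constant along the required curves by \eqref{eq:Z}.
\end{proof}

\subsection{Collapse without shocks}

Choose odd functions $\psi,X_0\in C^\infty(\R)$ as follows.
\begin{itemize}
\item $\psi$ is nondecreasing, $\psi(\sigma)=\sigma$ on $[-1,1]$, $\psi$ is constant on $[2,\infty)$, and $|\psi|\le1+\eta$.
\item $X_0=0$ on $[-1,1]$, $X_0'>0$ elsewhere, and $X_0(\sigma)=\sigma$ for $|\sigma|\ge2$.
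\end{itemize}
For $0\le\delta\le1$ let $Z_\delta,P_\delta,M_\delta$ correspond to
\[
a=b=\psi,\qquad t_0=0,\qquad X(\sigma)=X_\delta(\sigma):=X_0(\sigma)+\delta\sigma.
\]
They are affine functions of $\delta$. On the square $Q=[-1,1]^2$ the system \eqref{eq:Vol} for $\delta=0$ is homogeneous, and hence
\begin{equation}\label{eq:square}
Z_0=0\quad\text{on }Q.
\end{equation}

\begin{lemma}\label{l:focus}
For $0<\delta\le1$ this construction gives a solution $w_\delta=(q_\delta,u_\delta)\in C^\infty(\R^2)$ of \eqref{eq:p} with the following properties.
\begin{itemize}
\item[(i)] $|q_\delta|,|u_\delta|\le1+2\eta$, the total variation of $w_\delta(t,\cdot)$ is bounded by an absolute constant, and $w_\delta=(0,\pm\psi(2))$ for $\pm x\ge4+|t|$.
\item[(ii)] There is an open set $\Omega\subset\R^2$ of full measure, containing $\{t<0\}$, such that $(\delta,t,x)\mapsto w_\delta(t,x)$ extends smoothly to $[0,1]\times\Omega$.
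\item[(iii)] For $t<0$ the solution $w_\delta$ does not depend on the ramp $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\psi$ is nondecreasing, $(\beta-\alpha)q\ge0$. Hence $(\beta-\alpha)L\le0$ by \eqref{eq:sign}, and the integral operators in \eqref{eq:Vol} preserve positivity on \emph{both} sides of the diagonal. Picard iteration yields
\begin{equation}\label{eq:lower}
P_\delta\ge\tfrac12X_0'(\beta)+\tfrac\delta2,\qquad M_\delta\ge\tfrac12X_0'(\alpha)+\tfrac\delta2\qquad\text{on }\R^2.
\end{equation}
So Lemma \ref{l:char} applies when $\delta>0$. Both Riemann invariants are nondecreasing in $x$ and bounded by $1+\eta$. If $\pm x\ge4+|t|$, then $\pm\alpha,\pm\beta\ge2$ by \eqref{eq:cone}. This proves (i). Negative times correspond to $\beta<\alpha$, where \eqref{eq:Vol} involves only values $q\le0$. This proves (iii).

Let $\Omega$ be the set of regular values of $Z_0$. It has full measure by Sard's theorem, and it is open because $Z_0$ is proper by \eqref{eq:cone}. Let $(t,x)\in\Omega$. The points $Z_\delta^{-1}(t,x)$ stay bounded as $\delta\to0$, so $(t,x)$ has a preimage under $Z_0$. Near that preimage, the implicit function theorem solves $Z_\delta(\alpha,\beta)=(t',x')$ smoothly for $(\delta,t',x')$ close to $(0,t,x)$. For $\delta>0$ this solution is $Z_\delta^{-1}(t',x')$, by injectivity. This gives the smooth extension.

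It remains to show that $P_0,M_0>0$ at every point where the time component of $Z_0$ is negative. By \eqref{eq:cone} and \eqref{eq:square}, such a point has $\beta<\alpha$ and lies outside $Q$. If $|\beta|>1$, then $P_0>0$ by \eqref{eq:lower}. If $|\beta|\le1$, then $\alpha>1$ and $\psi'(\beta)=1$, so
\[
P_0(\alpha,\beta)\ge\int_1^\alpha(LM_0)(\alpha',\beta)\dd\alpha'.
\]
In this integral $M_0>0$ by \eqref{eq:lower}, and $L>0$ because $\psi(\alpha')>1\ge\psi(\beta)$. Thus $P_0>0$. The argument for $M_0$ is symmetric.
\end{proof}

We denote the extension at $\delta=0$ by $w_0$. It is smooth for $t<0$. At $t=0$ the velocities $\psi\circ X_\delta^{-1}$ converge to a function that jumps from $-1$ to $1$.

\subsection{Arrival times}

After the collapse, the strain level $s$ reaches the point $x$ at about the time $|x|/c(s)$. We need this with a time error of order $\delta$.

\begin{definition}
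A function $q(t,x)$ is \emph{$(\zeta,\tau)$-timed} if $|q|\le1+\zeta$ and, for all $s\in[0,1]$ and all $(t,x)$ in its domain,
\begin{align}
q(t,x)\ge s+\zeta\quad&\Longrightarrow\quad t\ge\frac{|x|}{c(s)}-\tau,\label{eq:t1}\\
q(t,x)\le s-\zeta\quad&\Longrightarrow\quad t\le\frac{|x|}{c(s)}+\tau.\label{eq:t2}
\end{align}
\end{definition}

\begin{lemma}\label{l:timed}
There is $C_0>0$ such that $q_\delta$ is $(4\eta,C_0\delta)$-timed on $\R^2$ for all $0<\delta\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:square} we can choose $C_0$ such that $|t_*|+2|x_*|\le C_0\delta$ for all $(t_*,x_*)\in Z_\delta(Q)$. Let $(t,x)=Z_\delta(\alpha,\beta)$. If $\beta\le\alpha$, then $t\le0$ and $q\le0$, and both implications hold. Assume from now on that $\alpha<\beta$.

Suppose first that $\alpha>1$; the case $\beta<-1$ is symmetric. Then $q<4\eta$, so only \eqref{eq:t2} has to be checked. Along the segment from $(\alpha,\alpha)$ to $(\alpha,\beta)$ the strain is nondecreasing and starts from $0$. If its final value is at most $s$, then ${\rm d}x=c\dd t\ge c(s)\dd t$ on the segment. Since $X_\delta(\alpha)\ge0$, we get $x\ge c(s)t$.

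Now let $\alpha\le1$ and $\beta\ge-1$. Consider the segment to $(\alpha,\beta)$ from the point $(\max\{\alpha,-1\},\min\{\beta,1\})$ of $Q$, and let $(t_*,x_*)$ be the image of that point. Along the segment $\alpha$ does not increase and $\beta$ does not decrease, so ${\rm d}t\ge0$ and $|{\rm d}x|\le c\dd t$ by \eqref{eq:forms}. Moreover $\varphi$ is nonnegative and varies by at most $\eta$, so $q$ is nonnegative and varies by at most $3\eta$.

If $q(\alpha,\beta)\ge s+4\eta$, then $c\le c(s)$ on the segment. Hence $|x-x_*|\le c(s)(t-t_*)$, which gives \eqref{eq:t1}. If $q(\alpha,\beta)\le s-4\eta$, then $c\ge c(s)$ on the segment. In this case $\varphi(\alpha,\beta)<1$, so we cannot have both $\alpha<-1$ and $\beta>1$. The segment therefore lies on a coordinate line, and $|x-x_*|=\int c\dd t\ge c(s)(t-t_*)$. This gives \eqref{eq:t2}.
\end{proof}

\subsection{Perturbed data and viscosity}

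The next lemma is used only for Theorem \ref{t:visc}.

\begin{lemma}\label{l:stab}
For every $T_1>0$ there is $r>0$ with the following property. Let $0<\delta\le1$ and $t_0\in[-1,-\frac12]$. Let $\bar w^0$ be a smooth datum, constant near $+\infty$ and near $-\infty$, with $\|\bar w^0-w_\delta(t_0,\cdot)\|_{C^1}\le r\delta$.
\begin{itemize}
\item[(i)] System \eqref{eq:p} has a smooth solution $\bar w=(\bar q,\bar u)$ on $[t_0,T_1]\times\R$ with datum $\bar w^0$. For every $(t,x)$ in this set there is $(t',x')$ such that
\begin{equation}\label{eq:graph}
|t-t'|+|x-x'|+|\bar w(t,x)-w_\delta(t',x')|\le\delta.
\end{equation}
In particular, $\bar q$ is $(4\eta+\delta,(C_0+2)\delta)$-timed.
\item[(ii)] For small $\nu>0$, the system obtained by adding $\nu\pax^2u$ to the right-hand side of the second equation in \eqref{eq:p} has a smooth solution on $[t_0,T_1]\times\R$ with datum $\bar w^0$. It converges uniformly to $\bar w$ as $\nu\to0$.
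\end{itemize}
\end{lemma}

\begin{proof}
(i) We relabel the characteristics of $w_\delta$ by their positions $\hat\alpha(\alpha)$, $\hat\beta(\beta)$ at time $t_0$. By \eqref{eq:forms}, $\hat\alpha'=2\sqrt c\,M_\delta$ and $\hat\beta'=2\sqrt c\,P_\delta$, evaluated where the characteristic crosses $t=t_0$. These derivatives are bounded uniformly in $\delta$ and $t_0$. Indeed, crossing points with $|x|\le5$ correspond to a fixed compact set of labels by \eqref{eq:cone}, and at all others $P_\delta=M_\delta=\frac{1+\delta}2$.

In the new labels, $Z_\delta$ solves \eqref{eq:Z} with $X(\sigma)=\sigma$ and with $a,b$ equal to the Riemann invariants of $w_\delta(t_0,\cdot)$. These are bounded in $C^1$ uniformly in $\delta$ and $t_0$, by Lemma \ref{l:focus}. The corresponding solution of \eqref{eq:Vol} is $\hat P=P_\delta/\hat\beta'$, $\hat M=M_\delta/\hat\alpha'$. By \eqref{eq:lower}, $\hat P,\hat M\ge c_1\delta$ with a uniform constant $c_1>0$.

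Now replace $a,b$ by the Riemann invariants of $\bar w^0$, assuming $r\le1$. The bounded functions $a'$, $b'$, $L$, $D$ in \eqref{eq:Vol} change by $O(r\delta)$ in the supremum norm. We apply Gronwall's inequality in the variable $\hat\beta-\hat\alpha$ on the strip $0\le\hat\beta-\hat\alpha\le2(T_1+2)$. It shows that $\hat P,\hat M$ are uniformly bounded there and change by at most $Cr\delta$. By \eqref{eq:forms}, the same bound holds for the change in $(t,x,q,u)$, with $C$ independent of $r$, $\delta$ and $t_0$. For small $r$ positivity is preserved, so Lemma \ref{l:char} applies, and \eqref{eq:graph} follows by comparing points with equal labels. The last assertion follows from Lemma \ref{l:timed} and $c\ge\frac12$.

(ii) The solution $\bar w$ is smooth and constant for large $|x|$. The difference $(R,S)=(q^\nu-\bar q,u^\nu-\bar u)$ must vanish at $t_0$ and solve
\[
R_t=S_x,\qquad S_t=c(q^\nu)^2R_x+\big(c(q^\nu)^2-c(\bar q)^2\big)\bar q_x+\nu S_{xx}+\nu\bar u_{xx}.
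\]
By the standard local theory of symmetric hyperbolic--parabolic systems \cite{Ka}, there is a unique solution with values in all spaces $H^j(\R)$, and it continues as long as its $H^2$ norm is bounded. Let
\[
E=\sum_{j=0}^2\int_\R \big(c(q^\nu)^2|\pax^jR|^2+|\pax^jS|^2\big)\dd x.
\]
In $E'$ the top order hyperbolic terms cancel after an integration by parts, and the contribution of $\nu S_{xx}$ is nonpositive. Since $H^2\subset W^{1,\infty}$, we get $E'\le C(E+\nu^2)$ as long as $E\le1$, with $C$ depending on $\bar w$ but not on $\nu$. Hence $E=O(\nu^2)$ on $[t_0,T_1]$ for small $\nu$.
\end{proof}

\section{Branching potentials}\label{s:bp}

From now on $q$ and $u$ take values in $\R^2$. For $V\in C^\infty(\R^2)$ and $\nu\ge0$ we consider
\begin{equation}\label{eq:sys}
\pat q=\pax u,\qquad\pat u=\pax\big(q-\ep\nabla V(q)\big)+\nu\pax^2u.
\end{equation}
Given four ramps $g_i^\pm$, $i=1,2$, define
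\[
V^\pm(q)=\sum_{i=1}^2\int_0^{q_i}(q_i-s)\big(k(s)+g_i^\pm(s)\big)\dd s.
\]
For $V=V^\pm$ and $\nu=0$, system \eqref{eq:sys} splits into two copies of \eqref{eq:p}, with speeds $c_i^\pm=\sqrt{1-\ep(k+g_i^\pm)}$. We shall see that a wave whose first component focuses first stays near
\[
\K^+=\overline{\{q\in[-1,1]^2:\ q_2\le0\ \text{ or }\ q_1=1\ \text{ or }\ g_1^+(q_1)>g_2^+(q_2)\}},
\]
while for the opposite order it stays near
\[
\K^-=\overline{\{q\in[-1,1]^2:\ q_1\le0\ \text{ or }\ q_2=1\ \text{ or }\ g_2^-(q_2)>g_1^-(q_1)\}}.
\]
Finally, let $p^\pm\in\R^2$ be defined by $g_1^\pm(p_1^\pm)=g_2^\pm(p_2^\pm)=\frac12$.

\begin{definition}
A function $V\in C_c^\infty((-3,3)^2)$ is a \emph{branching potential} if there are ramps $g_i^\pm$ such that
\begin{itemize}
\item[(i)] $V=V^+$ in a neighborhood of $\K^+$ and $V=V^-$ in a neighborhood of $\K^-$;
\item[(ii)] $p^+\ne p^-$.
\end{itemize}
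\end{definition}

\subsection{The order of focusing}

\begin{lemma}\label{l:order}
Let $\tilde q_i$ be $(\zeta,\tau)$-timed for the speed $c_i^+$, $i=1,2$, and let $\tau'>2\tau$. Then the point $q=(\tilde q_1(t+\tau',x),\tilde q_2(t,x))$ is within distance $\zeta$ of $\K^+$ wherever it is defined. The same holds for $c_i^-$ and $\K^-$ with the two components exchanged.
\end{lemma}

\begin{proof}
If $q_2\le\zeta$ or $q_1\ge1-\zeta$, the claim follows from $|q_i|\le1+\zeta$. Otherwise $s_1=\max\{q_1+\zeta,0\}$ and $s_2=q_2-\zeta$ lie in $[0,1]$, and \eqref{eq:t1}--\eqref{eq:t2} give
\[
\frac{|x|}{c_2^+(s_2)}\le t+\tau<t+\tau'-\tau\le\frac{|x|}{c_1^+(s_1)}.
\]
Thus $c_1^+(s_1)<c_2^+(s_2)$, that is, $g_1^+(s_1)>g_2^+(s_2)$. So $(s_1,s_2)\in\K^+$. It also follows that $s_1>0$, and therefore $s_1=q_1+\zeta$.
\end{proof}

\subsection{From branching potentials to solutions}

\begin{propo}\label{p:main}
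Let $V$ be a branching potential. There is $\ep_*>0$ such that for every $0<\ep\le\ep_*$ the following holds. System \eqref{eq:sys} with $\nu=0$ has, for small $\delta>0$, smooth solutions $w^\pm_\delta$ on $[-1,\infty)\times\R$. They take values in $[-2,2]^4$, and their total variation in $x$ is bounded by an absolute constant. Moreover:
\begin{itemize}
\item[(i)] there is one smooth datum $w^0$ such that $w_\delta^\pm(-1,\cdot)-w^0$ is supported in $[-5,5]$ and tends to zero in $C^\infty$;
\item[(ii)] $w_\delta^\pm\to w^\pm$ in $C_{\rm loc}([-1,\infty);L^1_{\rm loc})$, where $w^+$ and $w^-$ are smooth and equal for $t<0$ and differ at every $t>0$;
\item[(iii)] for every $T'>0$ there are nonempty $C^1$-open sets $\mathcal O^\pm\subset C_c^\infty(\R;\R^4)$ such that, for $h\in\mathcal O^\pm$, small $\delta$ and then small $\nu$, system \eqref{eq:sys} has a smooth solution on $[-1,T']$ with values in $[-2,2]^4$ and datum $w^0+\delta h$. As first $\nu\to0$ and then $\delta\to0$, it converges to $w^\pm$ in $L^1_{\rm loc}$.
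\end{itemize}
\end{propo}

\begin{proof}
Choose $\eta\le\frac1{32}$ so small that $16\eta<|p^+-p^-|$ and that $V=V^\pm$ on the open $6\eta$-neighborhood of $\K^\pm$. Let $\ep_*=\frac\eta4$. Denote by $w^\pm_{i,\delta}$ the solution of Lemma \ref{l:focus} for the ramp $g_i^\pm$. Take $C_0$ valid for all four ramps and set $K=2C_0+5$. For $\delta\le\min\{\eta,\frac1{2K}\}$ define, listing the pairs $(q_1,u_1)$ and $(q_2,u_2)$,
\begin{equation}\label{eq:shift}
\begin{split}
w_\delta^+(t,x)&=\big(w^+_{1,\delta}(t+K\delta,x),\ w^+_{2,\delta}(t,x)\big),\\
w_\delta^-(t,x)&=\big(w^-_{1,\delta}(t,x),\ w^-_{2,\delta}(t+K\delta,x)\big).
\end{split}
\end{equation}
These functions solve the inviscid system with potential $V^\pm$. By Lemmas \ref{l:timed} and \ref{l:order}, their strains stay within $4\eta$ of $\K^\pm$. Hence both solve the inviscid system with potential $V$. The bounds follow from Lemma \ref{l:focus}(i).

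By Lemma \ref{l:focus}, $w_\delta^\pm(-1,x)$ is smooth in $(\delta,x)$ up to $\delta=0$ and independent of $\delta$ for $|x|\ge5$. Its value $w^0$ at $\delta=0$ does not depend on the sign. This proves (i). It also gives $h^\pm\in C_c^\infty(\R;\R^4)$ such that
\begin{equation}\label{eq:taylor}
w_\delta^\pm(-1,\cdot)=w^0+\delta h^\pm+O(\delta^2)\qquad\text{in }C^1.
\end{equation}

By Lemma \ref{l:focus}(ii) and (iii), $w_\delta^\pm$ converges almost everywhere to $w^\pm=(w^\pm_{1,0},w^\pm_{2,0})$, and these limits are smooth and equal for $t<0$. The bound on the total variation and the equation give a uniform bound for $\pat w^\pm_\delta(t,\cdot)$ in $L^1(\R)$. The theorems of Helly and Arzel\`a--Ascoli then give the convergence stated in (ii).

To separate the limits, note that $p_i^\pm\in(\frac18,\frac78)$ and that for all four ramps
\[
c_i^\pm(p_i^\pm+4\eta)<\sqrt{1-\ep/2}<c_i^\pm(p_i^\pm-4\eta).
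\]
Hence there is a nonempty open interval $A$ whose elements satisfy all these inequalities in place of $\sqrt{1-\ep/2}$. Fix $t>0$ and $x\in tA$. For small $\delta$, the conclusion of \eqref{eq:t1} fails for $s=p_i^\pm+4\eta$, and that of \eqref{eq:t2} fails for $s=p_i^\pm-4\eta$, both at time $t$ and at time $t+K\delta$. So the strain of $w_\delta^\pm(t,x)$ is within $8\eta$ of $p^\pm$. Therefore the strains of the limits satisfy
\[
|q^+(t,x)-q^-(t,x)|\ge|p^+-p^-|-16\eta>0\qquad\text{for all }t>0\text{ and a.e. }x\in tA.
\]
This completes (ii).

For (iii), let $r$ be given by Lemma \ref{l:stab} for $T_1=T'+1$ and all four ramps. Let $\mathcal O^\pm$ be the set of $h\in C_c^\infty$ with $\|h-h^\pm\|_{C^1}<r$. If $h\in\mathcal O^\pm$ and $\delta$ is small, then by \eqref{eq:taylor} the datum $w^0+\delta h$ is within $r\delta$ of $w_\delta^\pm(-1,\cdot)$ in $C^1$. We apply Lemma \ref{l:stab} to each component, with $t_0=-1+K\delta$ for the advanced one and $t_0=-1$ for the other, and shift time as in \eqref{eq:shift}. This gives inviscid and viscous solutions on $[-1,T']$ with potential $V^\pm$ and datum $w^0+\delta h$.

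Since $K>2(C_0+2)$ and $\delta\le\eta$, Lemma \ref{l:order} keeps the inviscid strain within $5\eta$ of $\K^\pm$. By uniform convergence, the viscous strain is at distance less than $6\eta$ from $\K^\pm$ for small $\nu$. So these functions solve \eqref{eq:sys} with potential $V$. Finally, \eqref{eq:graph} and Lemma \ref{l:focus}(ii) show that the inviscid solutions converge boundedly almost everywhere to $w^\pm$ as $\delta\to0$.
\end{proof}

\section{The existence of a stored energy}\label{s:se}

\subsection{A moment problem}

The sets $\K^+$ and $\K^-$ both contain the origin and the point $(1,1)$. We must therefore make $V^+$ and $V^-$ agree near $(1,1)$ while keeping the two sets apart in between. This amounts to finding two measures with matching moments on disjoint increasing curves.

\begin{lemma}\label{l:V}
A branching potential exists.
\end{lemma}

\begin{proof}
Let $J=(\frac12,\frac34)$ and let $\gamma$ be an increasing diffeomorphism of $\R$ with $\gamma(s)=s^2$ on $J$. Put $\Gamma(s)=(s,\gamma(s))$ and $\xi=(1,-1)$. Let $f^-\in C^\infty(\R)$ be a probability density which is positive on $J$ and zero elsewhere.

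Let $\pi_1,\dots,\pi_4$ be the polynomials $1,p_1,p_2,p_1^2+p_2^2$. Their span $\Pi$ is invariant under translations. On $J$ the functions $\pi_l\circ\Gamma$ are $1,s,s^2,s^2+s^4$, which are linearly independent. Hence there are $\rho_j\in C_c^\infty(J)$ such that $\int\rho_j\,\pi_l(\Gamma)\dd s$ equals $1$ for $j=l$ and $0$ otherwise. For $0<d<\frac18$ set
\[
f^+=f^-+\sum_{j=1}^4\rho_j\int f^-\big(\pi_j(\Gamma-d\xi)-\pi_j(\Gamma)\big)\dd s.
\]
The correction is $O(d)$ and supported in a fixed compact subset of $J$. We fix $d$ so small that $f^+>0$ on $J$. By construction $\int f^+\pi(\Gamma)=\int f^-\pi(\Gamma-d\xi)$ for all $\pi\in\Pi$.

Let $\mu^-$ be the image of $f^-\dd s$ under $\Gamma$, and $\mu^+$ the image of $f^+\dd s$ under $\Gamma+d\xi$. Translation invariance of $\Pi$ gives
\begin{equation}\label{eq:moments}
\int\pi\dd\mu^+=\int\pi\dd\mu^-\qquad\text{for all }\pi\in\Pi.
\end{equation}
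Both are probability measures supported in $(\frac18,\frac78)^2$. We take for $g_i^\pm$ the distribution functions of their marginals. With $G^\pm(s)=\int_{-\infty}^sf^\pm$, these are
\[
g_1^-=G^-,\quad g_2^-=G^-\circ\gamma^{-1},\quad g_1^+(s)=G^+(s-d),\quad g_2^+(s)=G^+\big(\gamma^{-1}(s+d)\big).
\]
They are ramps. We have $p_2^-=\gamma(p_1^-)$ and $p_2^+=\gamma(p_1^+-d)-d<\gamma(p_1^+)$, so $p^+\ne p^-$.

Next, $V^+=V^-$ on the open set
\[
N=\{q_1,q_2<\tfrac18\}\cup\{q_1,q_2>\tfrac78\}.
\]
On the first part of $N$ the ramps do not contribute. On the second part
\[
V^\pm(q)=\frac12\int\big((q_1-p_1)^2+(q_2-p_2)^2\big)\dd\mu^\pm(p),
\]
and \eqref{eq:moments} applies.

We claim that $\K^+\cap\K^-\subset N$. Since $G^\pm$ and $\gamma$ are monotone,
\begin{align*}
\K^+&\subset\{q_2\le0\}\cup\{q_1=1\}\cup\{q_1\ge\tfrac18,\ q_2\le\tfrac78,\ q_2\le\gamma(q_1)-d\},\\
\K^-&\subset\{q_1\le0\}\cup\{q_2=1\}\cup\{q_2\ge\tfrac18,\ q_1\le\tfrac78,\ q_2\ge\gamma(q_1)\}.
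\end{align*}
Of the nine intersections of a set in the first line with a set in the second, only $\{q_1,q_2\le0\}$ and $\{(1,1)\}$ are nonempty. This proves the claim.

The compact sets $\K^+\setminus N$ and $\K^-\setminus N$ are thus disjoint. Choose $\chi\in C^\infty(\R^2)$ equal to $1$ near the first and to $0$ near the second. Choose $\chi_0\in C_c^\infty((-3,3)^2)$ equal to $1$ on $[-2,2]^2$. Then $V=\chi_0\big(\chi V^++(1-\chi)V^-\big)$ is a branching potential.
\end{proof}

\subsection{Isotropic realization}

A small stretch in the direction $e_1$ allows an isotropic energy to distinguish the two shear polarizations. For $n\ge1$ let $\lambda_n=1+2^{-n}$ and $\kappa_n=2^{-n}/10$. Let $F_n(z)$ be the matrix with columns $\lambda_ne_1$, $e_2$ and $z\in\R^3$. Then
\[
I(F_n(z))=\begin{pmatrix}1+\lambda_n^2\\ \lambda_n^2\\0\end{pmatrix}+\begin{pmatrix}1&1&1\\1&\lambda_n^2&1+\lambda_n^2\\0&0&\lambda_n^2\end{pmatrix}\begin{pmatrix}z_1^2\\z_2^2\\z_3^2\end{pmatrix}.
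\]
The square matrix has determinant $\lambda_n^2(\lambda_n^2-1)\ne0$. So $z\mapsto I(F_n(z))$ is a diffeomorphism of $(0,\infty)^3$ onto an open set. Let $V$ be the potential of Lemma \ref{l:V}, and let $\chi_1\in C_c^\infty(-1,1)$ equal $1$ near $0$. The formula
\[
\omega_n\big(I(F_n(z))\big)=-\kappa_n^2\,V\Big(\frac{z_1}{\kappa_n}-4,\frac{z_2}{\kappa_n}-4\Big)\,\chi_1\Big(\frac{z_3-1}{\kappa_n}\Big),\qquad z\in(0,\infty)^3,
\]
has a compactly supported right-hand side. After extension by zero it defines $\omega_n\in C_c^\infty(\R^3)$.

If $|z_3-1|\le\kappa_n$, then $\det F_n(z)-1\in2^{-n}[0.85,1.15]$. These intervals are pairwise disjoint. Hence the supports of the $\omega_n$ are pairwise disjoint, and they lie in a fixed compact set. We put
\[
\omega=\sum_{n\ge1}\ep_n\omega_n,\qquad W=W_0+\omega\circ I.
\]
Here $\ep_n\in(0,\ep_*]$ are chosen so small that the series converges in $C^\infty$, that $\|\omega\circ I\|_{C^m}\le\theta_0$, and that $\frac12|F|^2+\omega(I(F))$ is uniformly convex. Then $W$ has the form required in Theorem \ref{t:main}.

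\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:visc}]
Given functions $q,u$ of $(t,x_3)$ with values in $[-2,2]^2$, set
\begin{equation}\label{eq:embed}
F=F_n(z),\qquad z=\big(\kappa_n(4+q_1),\ \kappa_n(4+q_2),\ 1\big),\qquad v=\kappa_n(u_1,u_2,0).
\end{equation}
Then $F$ is a gradient, $\det F=\lambda_n$, and \eqref{eq:E1} reads $\pat q=\partial_3u$. Since $F$ is plane,
\[
\Div DW(F)=\partial_3\big(DW(F)e_3\big)=\partial_3\big(\nabla_z[W(F_n(z))]\big).
\]
Near the values in \eqref{eq:embed} only $\omega_n$ contributes to $\omega$, and $\chi_1$ equals $1$. Therefore
\[
\nabla_z[W(F_n(z))]=z+\lambda_nH'(\lambda_n)e_3-\ep_n\kappa_n(\nabla V(q),0).
\]
The third component is constant. So \eqref{eq:E2} is equivalent to the second equation of \eqref{eq:sys} with $\ep=\ep_n$ and $\nu=0$.

For the viscous term, note that $F^{-T}e_3=e_3$. Thus $\nabla vF^{-1}=\partial_3v\otimes e_3$ and $(\cof F)e_3=\lambda_ne_3$. Since $v_3=0$, the right-hand side of \eqref{eq:KV} equals $\nu\lambda_n\partial_3^2v$. Hence \eqref{eq:KV} reduces to \eqref{eq:sys} with viscosity $\lambda_n\nu$.

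We insert the solutions of Proposition \ref{p:main} for $\ep=\ep_n$ into \eqref{eq:embed}, and evaluate them at $(t/T-1,\,x_3/T)$. This change of variables moves the initial time to $0$ and the singular time to $T$. It preserves the inviscid equations and the total variation, and it multiplies the viscosity by a constant. The distance from $(\id,0)$ and the total variation are $O(2^{-n})$, so (iv) holds for large $n$. Parts (i) and (ii) of the proposition give (i), (iii) and the convergence in (ii). The smooth solutions satisfy the equations and the energy equality, and these pass to the limit, together with the initial condition, by bounded convergence. This proves Theorem \ref{t:main}. Part (iii) of the proposition gives Theorem \ref{t:visc}.
\end{proof}

\begin{remark}
On a fixed time interval the example can be made periodic, and thus of finite energy on a torus. Outside a bounded interval in $x_3$, all the solutions $U_\delta^\pm$ equal the same two constant states, which differ only in the velocity. Far away, join these states by a slowly varying velocity profile. By scaling, the resulting classical solution exists on the given time interval if the profile varies slowly enough. By finite speed of propagation, the pieces can be glued and repeated periodically.
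\end{remark}

\begin{remark}\label{r:dense}
The proof uses $W$ only near $SO(3)$. Let $W_*$ be any smooth, isotropic and frame-indifferent energy with a stress-free reference state and positive shear and bulk moduli. Normalize the shear modulus to $1$. The Lam\'e constants of $W_0$ are $H''(1)-1$ and $1$, so we can choose $H$ such that $W_*-W_0$ vanishes on $SO(3)$ together with its first two derivatives. Replacing $W_*$ by $W_0$ in a $\rho$-neighborhood of $SO(3)$, by means of a cutoff depending on $|F^TF-\id|^2/\rho^2$, changes it by $O(\rho)$ in $C^2$. We then add $\ep_n\omega_n\circ I$ for all large $n$. The resulting energy has the solutions described in Theorems \ref{t:main} and \ref{t:visc}. Consequently, no nonempty $C^2$-open class of such materials is free of this phenomenon.
\end{remark}

\end{document}
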